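\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\hypersetup{pdfborder=0 0 0}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\Om}{\widetilde{\Omega}}
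\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\HTlog}{HTlog}

\begin{document}

\title[The moduli space of generalized representations]{The moduli space of generalized representations of a $p$-adic curve and its homotopy type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-adic Simpson correspondence relates Higgs bundles on a curve to generalized representations, that is, to bundles for the v-topology.
For every reductive group, we construct a rigid analytic moduli space of semistable generalized representations, proper over the Hitchin base.
We prove that it has the profinite homotopy type of the moduli space of Higgs bundles, and hence, in degree zero, that of the complex character variety.
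The derived direct images under the two Hitchin morphisms are canonically and multiplicatively isomorphic, also with $p$-torsion coefficients.
For $\mathrm{GL}_n$, the new moduli space is not algebraic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a compact Riemann surface, the Non-Abelian Hodge Theorem gives a homeomorphism between the character variety and the moduli space of semistable Higgs bundles of degree zero \cite{Si94}. The two varieties are very different, but they have the same homotopy type. This fact underlies the study of their cohomology, and is needed even to state the identity $P=W$.

We work instead with a smooth projective curve $X$ of genus $g\ge2$ over a complete algebraically closed extension $K$ of $\BQ_p$, and with a connected reductive group $G$. Here Higgs bundles correspond to the generalized representations of Faltings \cite{Fa05}, \cite{AGT}, which are the $G$-bundles on $X$ for the v-topology. Heuer \cite{He2} constructed their moduli stack $\CM_v$, together with a morphism to the analytic Hitchin base $\bA$. Heuer and Xu \cite{HX} compared it with the stack $\CM_{\Dol}$ of Higgs bundles: there are a Picard stack $\widehat\CP$ over $\bA$, a $\widehat\CP$-torsor $\CH$, and an isomorphism
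\begin{equation}\label{hxiso}
\CH\times^{\widehat\CP}\CM_{\Dol}\simeq\CM_v .
\end{equation}

Two parts of the complex theory have so far had no counterpart. The first is the moduli space itself. A rigid analytic moduli space of generalized representations is known in rank one \cite{He1}, and for $\mathrm{GL}_n$ over the locus of smooth spectral curves \cite[Theorem 1.1.3]{HX}. For curves with good reduction, the two stacks are also known to be isomorphic over a small disc in $\bA$ \cite{AHLB}. The second is the comparison of topologies. After choosing an exponential and a lift of $X$, Heuer and Xu obtain a homeomorphism between the sets of $K$-points. It concerns the $p$-adic topology, and does not compare cohomology groups or fundamental groups. Restricting to genuine representations does not help: already the continuous characters of $\pi_1(X)$ form an infinite disjoint union of open polydiscs.

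In this paper we settle both problems, for every $G$ and over the whole Hitchin base. We place $\CH$ in a family of torsors indexed by $\lambda\in\BA^1$, trivial at $\lambda=0$. In Definition \ref{defneutral} we reduce this family to a torsor $\CT^o$ under the neutral component $\CP^o$ of Ng\^o's Picard stack. We show in Theorem \ref{ss} that twisting by $\CT^o$ respects semistability. In Theorem \ref{moduli} we deduce that, if $M_{\Dol}$ is the moduli space of semistable Higgs bundles of a fixed topological type, then
\begin{equation}
M_v:=\CT^o_{1}\times^{\CP^o}M_{\Dol}
\end{equation}
is a rigid analytic space, proper over $\bA$, and is the moduli space of semistable generalized representations of that type.

For $G=\mathrm{GL}_n$ the space $M_v$ is not the analytification of any variety (Proposition \ref{nonalg}). Its topology is algebraic all the same. Let $\Lambda=\BZ/m$, where $m$ may be divisible by $p$. In Theorem \ref{direct} we construct a canonical isomorphism between the direct images under the two Hitchin morphisms,
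\begin{equation}\label{introdirect}
Rh_{v,*}\Lambda\simeq(Rh_{\Dol,*}\Lambda)^{\an},
\end{equation}
compatible with cup products. There are similar isomorphisms for the moduli stacks and for intersection cohomology. In Theorem \ref{homotopy} we prove that $M_v$ and $M_{\Dol}$ have the same profinite \'etale homotopy type. In degree zero this is the profinite homotopy type of the corresponding component $M_B$ of the complex character variety of genus $g$ (Corollary \ref{betti}). In particular, there is an isomorphism of graded rings
\begin{equation}
H^*(M_v,\Lambda)\simeq H^*_{\mathrm{sing}}(M_B(\BC),\Lambda).
\end{equation}

The isomorphism (\ref{introdirect}) depends on neither an exponential nor a lift of $X$. We obtain it from the family $\CT^o\times^{\CP^o}M_{\Dol}$ over the $\lambda$-line. It is essential to use the entire line: a $p$-adic disc has infinite cohomology modulo $p$, whereas the line is acyclic. For the fundamental group we use that $\CT^o$ is divisible, since $\lambda$ can be divided by any positive integer.

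The isomorphism (\ref{hxiso}) is our main input from $p$-adic Hodge theory. Its analogue in characteristic $p$ is due to Groechenig \cite{Gr} and Chen--Zhu \cite{CZ}. In that setting, de Cataldo, Groechenig and Zhang \cite{dCGZ} reduced the torsor to the neutral component, proved that the reduction respects semistability, and obtained an additive isomorphism of $\ell$-adic intersection cohomology groups. Herrero and Zhang \cite{HZ2} treated reductive groups. Sections \ref{secneutral} and \ref{secss} use this technique of reduction to the neutral component. Our parameter $\lambda$ plays the role of the parameter of the $\lambda$-connections of Deligne and Simpson \cite{Si97}, which serve to compare cohomology rings in \cite{HT} and \cite{dCZ}. Those comparisons rest on a contracting action of $\BG_m$, which we do not use. Rescaled torsors also occur in \cite{AGT}, and the cohomology of twists of complex projective fibrations is studied in \cite{Bai}.

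\section{The stack of twists}

\subsection{Review of analytic \'etale cohomology}\;

Throughout, $\Lambda=\BZ/m$ with $m\ge1$ arbitrary. An \emph{analytic space} is a partially proper rigid space over $K$. We view it as a Berkovich space without boundary, and its \'etale site is that of \cite{Be93}. Geometric points have the form $\Spa(C,\CO_C)$, with $C/K$ complete and algebraically closed.

Let $\CY$ be an algebraic stack locally of finite type over $K$. We denote by $\CY^\diamond$ the v-stack associated with $\Spa(R,R^+)\mapsto\CY(R)$. For a scheme, it is the diamond of the analytification. We omit the symbol $\diamond$ when no confusion can arise. If $f$ is a morphism from a v-stack to an analytic space $S$, then $Rf_*$ is the direct image to the \'etale site of $S$.

\begin{lem}\label{facts}\leavevmode
\begin{enumerate}
\item Let $\CF$ be an abelian \'etale sheaf on an analytic space. Its \'etale cohomology equals its v-cohomology. In particular, v-torsors under $\CF$ are \'etale torsors, and v-gerbes banded by $\CF$ have sections \'etale locally.
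\item Let $Y,Z$ be rigid spaces, with $Y$ seminormal. Every morphism $Y^\diamond\to Z^\diamond$ over $K$ comes from a unique morphism $Y\to Z$.
\item Let $h:\CY\to S$ be a morphism from an algebraic stack to a scheme, both of finite type over $K$. For a bounded constructible complex $\CF$ of $\Lambda$-modules, we have $(Rh_*\CF)^{\an}\simeq Rh^\diamond_*\CF$.
\item A scheme of finite type over $K$ and its analytification have the same finite \'etale covers.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), combine \cite[\S\S8.2, 8.3]{Hu} with \cite[14.7, 14.8, 15.6]{Sch}. For (2), replace $Z$ by its seminormalization and apply \cite[Proposition 10.2.3]{SW}. For schemes, (3) is the main theorem of \cite{Be95}, which only requires $m$ to be invertible in $K$. The case of stacks follows by taking a smooth hypercover by schemes of finite type. Item (4) is the Riemann existence theorem of \cite{Lu}.
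\end{proof}

\subsection{Review of the Hitchin fibration}\;

Put $\Om=\Omega^1_X(-1)$, where $(-1)$ is a Tate twist. Let $\CM_{\Dol}$ be the algebraic stack of pairs $(E,\theta)$, with $E$ a $G$-bundle on $X$ and $\theta\in H^0(X,\mathrm{ad}E\otimes\Om)$. Let $A$ be the Hitchin base and $\bA=A^{\an}$.

The regular centralizer $J$ is a smooth commutative affine group scheme over $X\times A$; see \cite[\S\S2.1, 4.3]{Ngo}. If $(E,\theta)$ lies over $a\in A$, there is a canonical homomorphism $J_a\to\underline{\mathrm{Aut}}(E,\theta)$. Its differential sends the tautological section $\tau\in H^0(X\times A,\Lie J\otimes\Om)$ to $\theta$. The Picard stack $\CP\to A$ of $J$-torsors on $X$ is smooth, and it acts on $\CM_{\Dol}$. We denote by $\CP^o\subset\CP$ the open substack of fiberwise neutral components, and by $\pi_0=\CP/\CP^o$ the \'etale sheaf of components.

\begin{lem}\label{picard}\leavevmode
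\begin{enumerate}
\item The stack $\CP^o$ is of finite type. For $N\ge1$, the morphism $[N]:\CP^o\to\CP^o$ is \'etale and surjective. Its fiber $\CP^o[N]$ over the unit section is a Deligne--Mumford stack \'etale over $A$.
\item The stalks of $\pi_0$ are finitely generated abelian groups.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $\CU\subset\CP^o$ is a quasi-compact open neighborhood of the unit section, then $\CU\times_A\CU\to\CP^o$ is surjective. The morphism $[N]$ induces multiplication by $N$ on the relative tangent complex $R\Gamma(X,\Lie J_a)[1]$. Hence it is relatively Deligne--Mumford and \'etale. On each fiber its image is an open subgroup of a connected group.

(2) Fix a geometric point $a$. Let $J_a^0\subset J_a$ be the subgroup of fiberwise neutral components. The quotient is a constructible sheaf with finite stalks, so its $H^1$ is finite. It is therefore enough to treat the stack of $J_a^0$-torsors.

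Over a dense open $U\subset X$, the group $J_a^0$ is the product of a torus $T$ and a vector group. Tori have trivial $H^1$ over the function field of $X$ and over its completions. Thus every $J_a^0$-torsor is generically trivial. Writing the generic fiber of $T$ as the quotient of an induced torus by a subtorus, we also see that it satisfies weak approximation. It follows that every torsor is obtained from the trivial one by modifications at finitely many points $x\in U$. Modifications by the vector group move in affine spaces, so they do not change the component. Modifications by $T$ are indexed by the lattices $X_*(T_x)$, which form a local system on the connected curve $U$. Hence the group of components is a quotient of a single lattice $X_*(T_x)$.
\end{proof}

\subsection{Reminder on the Heuer--Xu isomorphism}\;

Let $\CM_v$ be the v-stack sending a perfectoid space $S$ to the groupoid of $G$-torsors on $(X\times S)_v$. Let $\widehat J\subset J^{\an}$ be the open subgroup of topologically $p$-torsion elements. It has a logarithm $\widehat J\to\Lie J$, which restricts to an isomorphism between open subgroups \cite[\S3]{HX}.

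Let $\widehat\CP$ and $\widehat\CP_v$ be the Picard stacks over $\bA$ of $\widehat J$-torsors on $X\times S$, for the \'etale topology and for the v-topology. If $\nu$ is the projection from the v-site to the \'etale site, then $R^1\nu_*\CO=\Om$. Composing the logarithm with this identification gives a homomorphism
\[
\HTlog:\widehat\CP_v\to\bA_J,\qquad \bA_J(S):=H^0(X\times S,\Lie J\otimes\Om).
\]

\begin{thm}[Heuer--Xu]\label{hx}\leavevmode
\begin{enumerate}
\item The v-stack $\CM_{\Dol}^\diamond$ is the stack of analytic Higgs bundles on $X\times S$.
\item The sequence of Picard v-stacks $1\to\widehat\CP\to\widehat\CP_v\to\bA_J\to0$ is exact.
\item Let $\CH$ be the fiber of $\HTlog$ over $\tau$. Sending $(F,(E,\theta))$ to the v-bundle $F\cdot E:=F\times^{\widehat J}\nu^*E$ defines the isomorphism (\ref{hxiso}) over $\bA$.
\item A v-bundle carries a canonical Higgs field, compatible with extension of the structure group. For $F\in\CH$, the canonical Higgs field of $F\cdot E$ is the one induced by $\theta$.
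\end{enumerate}
\end{thm}

Items (1), (2) and (3) are Theorems 1.7.1, 1.3.1 and 1.3.3 of \cite{HX}. Item (4) is part of the construction of (\ref{hxiso}) in \cite[\S\S4--6]{HX}.

\begin{rmk}
A Kostant section identifies $J$-torsors with everywhere regular Higgs bundles, both algebraically and analytically. By Theorem \ref{hx}.(1), it follows that $\CP^\diamond$ is the stack of analytic \'etale $J$-torsors. Extension of the structure group thus gives a homomorphism $\widehat\CP\to\CP^\diamond$, through which $\widehat\CP$ acts on $\CM_{\Dol}^\diamond$.
\end{rmk}

\subsection{The stack $\CT$}\;

Put $\bB=(A\times\BA^1)^{\an}$, and let $q:\bB\to\bA$ be the projection. For $\lambda\in K$, a subscript $\lambda$ denotes restriction to $\bA\times\{\lambda\}$.

\begin{defn}[The stack of twists]
Pull back the $\widehat\CP$-torsor $\widehat\CP_v\to\bA_J$ along the morphism $\bB\to\bA_J$, $(a,\lambda)\mapsto\lambda\tau(a)$. We define $\CT\to\bB$ to be the induced $\CP$-torsor.
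\end{defn}

Locally, a point of $\CT$ is a product $\widehat F\otimes F_0$, where $\HTlog(\widehat F)=\lambda\tau(a)$ and $F_0\in\CP_a$. We regard it as a $J_a$-torsor for the v-topology. The trivial torsor is a section of $\CT_0$, and Theorem \ref{hx}.(3) reads
\begin{equation}\label{T1}
\CT_1\times^{\CP}\CM_{\Dol}\simeq\CM_v .
\end{equation}
For $c\in K^\times$, let $\CT(c)$ be the pullback of $\CT$ by $(a,\lambda)\mapsto(a,c\lambda)$. Since $\HTlog$ is a homomorphism, the $N$-th power map gives isomorphisms
\begin{equation}\label{divT}
[N]_*\CT(c)\simeq\CT(Nc),
\end{equation}
compatible with the sections at $\lambda=0$.

\section{The stack of neutral twists}\label{secneutral}

\subsection{Sheaves on the affine line}\;

\begin{lem}\label{line}
Fix $\lambda\in K$, and let $i:\bA\to\bB$ be the corresponding section.
\begin{enumerate}
\item Let $\CF$ be a sheaf of $\Lambda$-modules on $\bB$ whose restriction to every geometric fiber of $q$ is locally constant with finite stalks. Then $Rq_*\CF\to i^*\CF$ is an isomorphism.
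\item Let $\CG$ be an abelian sheaf on $\bA$ with finitely generated stalks. Every section along $i$ of a $q^*\CG$-torsor extends uniquely to $\bB$.
\end{enumerate}
\end{lem}
\begin{proof}
For $r\in|K^\times|$, let $D_r$ be the closed disc of radius $r$ and center $\lambda$, and let $q_r:\bA\times D_r\to\bA$ be the projection. This is a compact map. By \cite[Theorem 5.3.1]{Be93}, the stalks of $R^jq_{r,*}$ are the cohomology groups of the geometric fibers, for any abelian sheaf.

Over a geometric point, the Kummer sequence gives
\[
H^1(D_r,\mu_m)=\CO(D_r)^\times/m,\qquad H^j(D_r,\mu_m)=0\quad(j\ge2);
\]
see \cite[\S6.1]{Be93}. A unit on $D_r$ is a constant times $1+u$, with $|u|<1$ and $u(\lambda)=0$. On $D_{\epsilon r}$ we have $|u|\le\epsilon$. If $\epsilon$ is small enough in terms of $m$ alone, then $1+u$ is an $m$-th power there. Hence
\begin{equation}\label{prozero}
H^1(D_r,\Gamma)\to H^1(D_{\epsilon r},\Gamma)\ \text{ is zero for every finite $\BZ/m$-module $\Gamma$.}
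\end{equation}

(1) By Lemma \ref{facts}.(4), the analytic affine line has no nontrivial finite \'etale cover. So $\CF$ is constant on each geometric fiber. The cone $C_r$ of $Rq_{r,*}\CF\to i^*\CF$ is then the sheaf $R^1q_{r,*}\CF$, placed in a single degree. By (\ref{prozero}), the maps $C_r\to C_{\epsilon r}$ vanish, so $R\varprojlim C_r=0$. The open discs exhaust the line and are interleaved with the closed ones. Thus $Rq_*\CF=R\varprojlim Rq_{r,*}\CF$, and (1) follows.

(2) We have $H^1(D_r,\BZ)=H^1(|D_r|,\BZ)=0$, because profinite groups have no nonzero continuous homomorphism to $\BZ$ and $|D_r|$ is contractible. Together with (\ref{prozero}), this shows that $H^1(\BA^{1,\an},\Gamma)\to H^1(D_r,\Gamma)$ is zero for every finitely generated $\Gamma$. Hence the class of the torsor in $R^1q_{r,*}q_r^*\CG$ vanishes at every stalk. Moreover $q_{r,*}q_r^*\CG=\CG$. So the restriction of the torsor to $\bA\times D_r$ is pulled back from $\bA$, and the given section extends uniquely to $\bA\times D_r$. We conclude by letting $r$ grow.
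\end{proof}

\subsection{The stack $\CT^o$}\;

The quotient $\CT/\CP^o$ is a torsor under $q^*\pi_0$, \'etale by Lemma \ref{facts}.(1). By Lemmas \ref{picard}.(2) and \ref{line}.(2), its section at $\lambda=0$ extends to a unique section $\sigma$ over $\bB$.

\begin{defn}[Neutral twists]\label{defneutral}
The stack $\CT^o\subset\CT$ of neutral twists is the preimage of $\sigma$.
\end{defn}

By construction $\CT^o$ is a $\CP^o$-torsor which induces $\CT$, and $\CT^o_0$ is trivialized. By the uniqueness in Lemma \ref{line}.(2), the isomorphisms (\ref{divT}) restrict to
\begin{equation}\label{div}
[N]_*\CT^o(c)\simeq\CT^o(Nc).
\end{equation}

A v-torsor under a smooth group over a rigid space need not be \'etale locally trivial. The next proposition is what allows us to remain within rigid geometry.

\begin{prop}\label{local}
The torsor $\CT^o$ has sections \'etale locally on $\bB$.
\end{prop}
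\begin{proof}
Let $V\subset\bB$ be an open polydisc centered at the origin, and let $\overline V$ be a closed polydisc containing it.

\textbf{Claim:} if $N$ is a large power of $p$, then $\CT^o(N)$ has a section over $V$.

Since $H^2(X,\Om^\vee)=0$, the Leray spectral sequence for $\nu$ gives a class $e\in H^1(X_v,\Om^\vee\otimes\CO)$ which maps to the identity in $H^0(X,\Om^\vee\otimes\Om)$. Represent $e$ by a \v Cech cocycle for a v-cover $X'\to X$ with $X'$ affinoid perfectoid. Then $\lambda\langle\tau,e\rangle$ is a cocycle with values in $\Lie J$, defined on the quasi-compact space $(X'\times_XX')\times\overline V$.

For $N$ a large power of $p$, the cocycle $N\lambda\langle\tau,e\rangle$ therefore takes values in an open subgroup on which the logarithm has an inverse. Applying this inverse gives a $\widehat J$-torsor on $(X\times V)_v$ whose image under $\HTlog$ is $N\lambda\tau$. This is a section $s$ of $\CT(N)$, equal to the trivial torsor at $\lambda=0$. Its class modulo $\CP^o$ differs from the distinguished one by a section of $q^*\pi_0$. The difference vanishes at $\lambda=0$, and the fibers of $V\to\bA$ are discs, so it vanishes everywhere. The Claim is proved.

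By (\ref{div}) and Lemma \ref{picard}.(1), the fiber of $\CT^o\to\CT^o(N)$ over $s$ is a v-torsor under $\CP^o[N]$. The sheaf of isomorphism classes of $\CP^o[N]$ and the sheaf of automorphisms of its unit are both \'etale sheaves. We apply Lemma \ref{facts}.(1) twice, first to a torsor under the former and then to a gerbe banded by the latter. It shows that this fiber has sections \'etale locally on $V$.
\end{proof}

\section{Semistability}\label{secss}

\subsection{Degrees of v-line bundles}\;

Let $L$ be a v-line bundle on $X_C$, and let $\ell\ne p$ be a prime. The Kummer sequence and Lemma \ref{facts}.(1) define
\[
\deg L:=c_1(L)\in H^2(X_C,\BZ_\ell(1))=\BZ_\ell .
\]
The sheaf $\widehat\BG_m$ is uniquely $\ell$-divisible, so $\widehat\BG_m$-torsors have degree zero. By (\ref{hxiso}) for $\BG_m$, after enlarging $C$ we can write $L$ as the product of such a torsor and an ordinary line bundle. Hence $\deg L$ is an integer, independent of $\ell$.

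\begin{defn}
A $G$-bundle on $(X_C)_v$ is semistable if, over every complete algebraically closed extension of $C$, every reduction $E_Q$ to a maximal parabolic subgroup $Q$ satisfies
\[
\deg\bigl(E_Q\times^Q\det(\mathfrak g/\mathfrak q)\bigr)\ge0 .
\]
\end{defn}

For $\mathrm{GL}_n$, this is the slope inequality for all v-subbundles. Recall that a Higgs bundle $(E,\theta)$ is semistable if the same inequality holds for the $\theta$-invariant reductions, that is, for those with $\theta\in H^0(\mathrm{ad}E_Q\otimes\Om)$. A superscript $ss$ denotes the substack of objects which are semistable at all geometric points.

\subsection{Neutral twists and semistable loci}\;

\begin{thm}\label{ss}
The open substack $\CM^{ss}_{\Dol}$ is stable under $\CP^o$, and (\ref{T1}) restricts to an isomorphism
\[
\CT^o_1\times^{\CP^o}\CM^{ss}_{\Dol}\simeq\CM_v^{ss}.
\]
In particular, $\CM_v^{ss}$ is open in $\CM_v$.
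\end{thm}
\begin{proof}
Since $\CT^o$ induces $\CT$, we have $\CT_1^o\times^{\CP^o}\CM_{\Dol}\simeq\CM_v$. Let $(E,\theta)$ be a Higgs bundle over a geometric point $a$. Let $F$ be a neutral twist over $(a,\lambda)$, where $\lambda\in\{0,1\}$. We have to show that $(E,\theta)$ is semistable if and only if $F\cdot E$ is. Here $F\cdot E$ is a Higgs bundle if $\lambda=0$, and a v-bundle if $\lambda=1$.

By Lemma \ref{parabolic} below, $J_a$ acts trivially on the closed subscheme of $E/Q$ which parameterizes $\theta$-invariant reductions. This subscheme is thus unchanged by twisting. Its sections over $X_C^\diamond$ are algebraic, by Lemma \ref{facts}.(2) and GAGA. We obtain a bijection $E_Q\mapsto F\cdot E_Q$ between the $\theta$-invariant reductions of $E$ and those of $F\cdot E$. When $\lambda=1$, every reduction of $F\cdot E$ is $\theta$-invariant, by Theorem \ref{hx}.(4).

The group $J_a$ acts on the line bundle $E_Q\times^Q\det(\mathfrak g/\mathfrak q)$ through a character $\chi:J_a\to\BG_m$ over $X_C$. Twisting by $F$ tensors this line bundle with $\chi_*F$. It remains to prove the following.

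\textbf{Claim:} $\deg\chi_*F=0$.

The function $F_0\mapsto\deg\chi_*F_0$ is a locally constant homomorphism $\CP_a\to\BZ$. It vanishes on $\CP_a^o$. It also vanishes on $\widehat\CP_a$, since $\chi$ maps $\widehat J_a$ to $\widehat\BG_m$. For the same reason,
\[
\deg\chi_*(\widehat F\otimes F_0)=\deg\chi_*F_0
\]
for every v-torsor $\widehat F$ under $\widehat J_a$. Hence $F\mapsto\deg\chi_*F$ is a morphism of sheaves from the restriction of $\CT/\CP^o$ to $\{a\}\times\BA^{1,\an}$ to the constant sheaf $\BZ$. Its composition with $\sigma$ is a locally constant function on the line which vanishes at $\lambda=0$. The Claim follows.
\end{proof}

In the next lemma, $\mathfrak c$ is the adjoint quotient of $\mathfrak g$, and $J_{\mathfrak c}$ is the regular centralizer over $\mathfrak c$.

\begin{lem}\label{parabolic}
For a parabolic subgroup $Q\subset G$, the canonical morphism $\mathfrak q\times_{\mathfrak c}J_{\mathfrak c}\to G$ factors through $Q$.
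\end{lem}
\begin{proof}
The source is smooth over $\mathfrak q$. So it is reduced, and the part lying over the regular semisimple elements is dense. The centralizer of a regular semisimple element of $\mathfrak q$ is a maximal torus of $Q$.
\end{proof}

\subsection{The moduli space of generalized representations}\;

The stack $\CM_{\Dol}$ is a disjoint union of $\CP^o$-stable substacks indexed by the topological type $\delta\in\pi_1(G)$. Twisting by $\CT_1^o$ gives a corresponding decomposition of $\CM_v$. For $\mathrm{GL}_n$ it is the decomposition by degree, by the Claim in the proof of Theorem \ref{ss}. From now on we fix $\delta$, and the superscript $ss$ refers to semistable objects of type $\delta$.

The stack $\CM_{\Dol}^{ss}$ is of finite type and has a good moduli space $M_{\Dol}$. The Hitchin morphism $h_{\Dol}:M_{\Dol}\to A$ is projective; see \cite{Fa93}, \cite{Si94}, \cite{HZ1}. Good moduli spaces commute with base change and are universal for maps to algebraic spaces \cite{Al}, so $\CP^o$ acts on $M_{\Dol}$. We replace $M_{\Dol}$ by its seminormalization. This changes neither its diamond nor its \'etale site, and the action lifts because $\CP^o$ is smooth. Put
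\[
\BM:=\CT^o\times^{\CP^o}M_{\Dol},\qquad M_v:=\BM_1 .
\]
Note that $\BM_0=M_{\Dol}^{\an}$.

\begin{thm}\label{moduli}\leavevmode
\begin{enumerate}
\item The v-sheaf $\BM$ is represented by a seminormal analytic space, locally projective over $\bB$. The same holds for $h_v:M_v\to\bA$.
\item There is a canonical morphism $\CM_v^{ss}\to M_v$ which, \'etale locally on $\bA$, is isomorphic to $\CM_{\Dol}^{ss}\to M_{\Dol}$.
\item Every morphism from $\CM_v^{ss}$ to a separated rigid space factors uniquely through $M_v$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) An \'etale morphism of Berkovich spaces is locally finite. By Proposition \ref{local}, every point of $\bB$ thus has an affinoid neighborhood $V$, with a finite \'etale Galois cover $V'\to V$ over which $\CT^o$ has a section. The section identifies $\BM_{V'}$ with the diamond of the projective $\CO(V')$-scheme
\[
W=M_{\Dol}\times_A\Spec\CO(V').
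\]
The space $W^{\an}$ is seminormal. By Lemma \ref{facts}.(2) and GAGA, the descent datum on $\BM_{V'}$ comes from a descent datum on $W$. Galois descent is effective for projective schemes, so $\BM_V$ is represented by a seminormal projective $\CO(V)$-scheme. The analytifications of these schemes glue by Lemma \ref{facts}.(2). The same argument applies over $\bA\times\{1\}$.

(2) This follows from Theorem \ref{ss} and Proposition \ref{local}.

(3) By Lemma \ref{facts}.(2), it suffices to factor the morphism as a map of v-sheaves. This is local on $\bA$. So we may consider a morphism $\phi$ to a separated rigid space $Z$ from a base change of $\CM^{ss}_{\Dol}$.

Let $R\to\CM^{ss}_{\Dol}$ be a smooth cover by a scheme of finite type. A good moduli space morphism is surjective and universally closed, so $R\to M_{\Dol}$ is an h-cover. It is thus refined by a proper surjection and a Zariski cover, and induces a v-cover of diamonds.

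In a geometric fiber of $\CM^{ss}_{\Dol}\to M_{\Dol}$, each point degenerates isotrivially, along a curve, to the unique closed point. Since $Z$ is separated, $\phi$ is constant on such a curve, hence on the fiber. The two pullbacks of $\phi$ to $\CM^{ss}_{\Dol}\times_{M_{\Dol}}\CM^{ss}_{\Dol}$ therefore agree at all geometric points. Their equalizer is closed, so they agree. We conclude by v-descent.
\end{proof}

In particular $M_v$ has the same singularities as $M_{\Dol}$. For $\mathrm{GL}_n$ and a degree prime to $n$, it is smooth.

\begin{prop}\label{nonalg}
Let $G=\mathrm{GL}_n$. For every degree, $M_v$ is not the analytification of an algebraic variety.
\end{prop}
\begin{proof}
Let $\bA^\circ\subset\bA$ be the locus of smooth spectral curves, and let $\Jac$ be their relative Jacobian. The torsor $\CT_1^o$ induces a class $t\in H^1(\bA^\circ,\Jac)$. By \cite[Theorem 1.1.3]{HX}, the sheaf of isomorphism classes of v-bundles has no section over $\bA^\circ$, whereas the one of Higgs bundles has. Thus $t\ne0$.

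Dilation by an integer $N\ge1$ is an automorphism of $\bA^\circ$. It lifts to the spectral curves, and multiplies $\tau$ by $N$. By (\ref{div}), it pulls $t$ back to $Nt$. So $t$ has infinite order. The open subspace $W=h_v^{-1}(\bA^\circ)$ is a $\Jac$-torsor of class $t+[\Pic^e]$ for some $e$. The class $[\Pic^e]$ is torsion, because the spectral curves carry their canonical bundles. Hence $[W]$ has infinite order.

Suppose that $M_v=Y^{\an}$ for a variety $Y$. Choose an affine open subset of $Y$ meeting $W$. Its complement cuts out a divisor $D$ on the smooth connected space $W$. In a fiber of $W\to\bA^\circ$ not contained in $D$, the complement of $D$ contains no complete curve. So $L=\CO(D)$ is ample on this fiber \cite[\S6]{Mu}. Since $\bA^\circ$ is connected, $\phi_L:\Jac\to\Jac^\vee$ is an isogeny of constant degree.

For $w\in W$, let $L_w$ be the pullback of $L$ by $x\mapsto x+w$. The morphism
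\[
W\to\Jac^\vee,\qquad w\mapsto L_w\otimes[-1]^*L_w^{-1},
\]
is equivariant with respect to $2\phi_L$. Therefore $(2\phi_L)_*[W]=0$, and $[W]$ is killed by the degree of $2\phi_L$. This is a contradiction.
\end{proof}

\section{Isomorphic direct images and homotopy types}

\subsection{Direct images}\;

\begin{prop}\label{restrict}
Let $h:\CY\to A$ be an algebraic stack of finite type with an action of $\CP^o$. Let $c\in K^\times$, and consider
\[
f:\CT^o(c)\times^{\CP^o}\CY\to\bB .
\]
Let $\CF$ be a complex of $\Lambda$-modules on the source. Assume that, in \'etale local trivializations of $\CT^o(c)$, it is isomorphic to the pullback of a bounded constructible complex $\CG$ on $\CY$. Then for every $\lambda\in K$ the restriction morphism
\[
Rq_*Rf_*\CF\to Rf_{\lambda,*}\CF_\lambda
\]
is an isomorphism.
\end{prop}
\begin{proof}
By Proposition \ref{local}, $f$ is \'etale locally on $\bB$ the diamond of $h\times\mathrm{id}:\CY\times\BA^1\to A\times\BA^1$. We apply Lemma \ref{facts}.(3) to $h\times\mathrm{id}$ and to $h$, together with smooth base change in algebraic geometry. It follows that $Rf_*\CF$ is \'etale locally isomorphic to $q^*(Rh_*\CG)^{\an}$. It also follows that the base change morphism
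\[
(Rf_*\CF)_\lambda\to Rf_{\lambda,*}\CF_\lambda
\]
is an isomorphism, since this can be checked \'etale locally.

The sheaves $R^jh_*\CG$ are constructible. Thus each $R^jf_*\CF$ is locally constant with finite stalks on the geometric fibers of $q$. The complex $Rf_*\CF$ is bounded below, so Lemma \ref{line}.(1) gives $Rq_*Rf_*\CF\simeq(Rf_*\CF)_\lambda$.
\end{proof}

\begin{thm}\label{direct}\leavevmode
\begin{enumerate}
\item There is a canonical isomorphism $Rh_{v,*}\Lambda\simeq(Rh_{\Dol,*}\Lambda)^{\an}$ on $\bA$, compatible with cup products and with change of $m$.
\item There are canonical isomorphisms of graded rings
\begin{gather*}
H^*(M_v,\Lambda)\simeq H^*(M_{\Dol},\Lambda),\qquad
H^*(\CM_v^{ss},\Lambda)\simeq H^*(\CM_{\Dol}^{ss},\Lambda),\\
H^*(\CM_v,\Lambda)\simeq H^*(\CM_{\Dol},\Lambda)\simeq H^*(\mathrm{Bun}_G,\Lambda),
\end{gather*}
where $\mathrm{Bun}_G$ is the algebraic stack of $G$-bundles on $X$.
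\item If $m$ is prime, there is a canonical isomorphism $Rh_{v,*}IC\simeq(Rh_{\Dol,*}IC)^{\an}$ for the intersection complexes with coefficients in $\Lambda$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Apply Proposition \ref{restrict} to $\CY=M_{\Dol}$, with $c=1$ and $\CF=\Lambda$. Together with Lemma \ref{facts}.(3), restriction to $\lambda=1$ and to $\lambda=0$ gives
\[
Rh_{v,*}\Lambda\xleftarrow{\ \sim\ }Rq_*Rf_*\Lambda\xrightarrow{\ \sim\ }(Rh_{\Dol,*}\Lambda)^{\an}.
\]
Restriction is multiplicative and is natural in $\Lambda$.

(2) The first isomorphism follows from (1) by taking cohomology and using Lemma \ref{facts}.(3). For the second, take $\CY=\CM_{\Dol}^{ss}$ and use Theorem \ref{ss}.

If $\CU\subset\CM_{\Dol}$ is open and of finite type, then so is $\CP^o\cdot\CU$, by Lemma \ref{picard}.(1). Thus $\CM_{\Dol}$ is an increasing union of $\CP^o$-stable open substacks of finite type. We apply Proposition \ref{restrict} to each of them and pass to the derived limit. This gives the third isomorphism. Finally, $(t,E,\theta)\mapsto(E,t\theta)$ is an $\BA^1$-homotopy retracting $\CM_{\Dol}$ onto $\mathrm{Bun}_G$.

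(3) Intersection complexes on rigid spaces are defined in \cite[\S4]{BH}. We normalize them to be in degree zero on the smooth locus. Their formation commutes with \'etale localization and with analytification. Hence the intersection complex of $\BM$ is locally the pullback of that of $M_{\Dol}$, and it restricts to the intersection complex of each $\BM_\lambda$. Proposition \ref{restrict} applies to it.
\end{proof}

\subsection{Homotopy types}\;

We call a morphism a \emph{profinite homotopy equivalence} if it induces an equivalence between the categories of finite \'etale covers, and an isomorphism on the cohomology of every local system of finite abelian groups. By \cite[Theorem 4.3]{AM}, this means that it induces a weak equivalence between the profinite completions of the \'etale homotopy types.

\begin{thm}\label{homotopy}
The inclusions
\[
M_v\hookrightarrow\BM\hookleftarrow M_{\Dol}^{\an}
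\]
are profinite homotopy equivalences.
\end{thm}
\begin{proof}
Fix $\lambda\in\{0,1\}$. By Proposition \ref{restrict}, the spaces $\BM$ and $\BM_\lambda$ have finitely many connected components. So each of their finite \'etale covers has bounded degree. Fix $d\ge1$ and put $N=d!$. In this proof, a cover is a finite \'etale cover of degree at most $d$.

Let $S$ be either $\bB$ or $\bA\times\{\lambda\}$, and put $M_S=M_{\Dol}^{\an}\times_{\bA}S$. By Lemma \ref{lift} below, a cover $W'\to M_S$ carries a unique action of $\CP^o$ lying over the action on $M_S$ composed with $[N]$. Using (\ref{div}), we obtain a morphism
\begin{equation}\label{twistcover}
\CT^o(1/N)\times^{\CP^o}W'\longrightarrow\CT^o\times^{\CP^o}M_S=\BM_S .
\end{equation}
It is a cover, because it is one \'etale locally on $S$. Lemma \ref{lift} applies equally to covers of $\BM_S$, and twisting by the inverse torsor gives an inverse construction. Thus (\ref{twistcover}) is an equivalence between covers of $M_S$ and covers of $\BM_S$. It commutes with restriction from $\bB$ to $\bA\times\{\lambda\}$.

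By Lemma \ref{facts}.(4) and homotopy invariance in characteristic zero, the covers of $M_{\bB}=(M_{\Dol}\times\BA^1)^{\an}$ and those of $M_{\Dol}^{\an}$ are both equivalent to the algebraic covers of $M_{\Dol}$. Since $d$ is arbitrary, $\BM_\lambda\hookrightarrow\BM$ induces an equivalence on finite \'etale covers.

We have also shown that every cover of $\BM$ has the form
\[
\BM'=\CT^o(1/N)\times^{\CP^o}M',
\]
where $M'\to M_{\Dol}$ is an algebraic cover with an algebraic action of $\CP^o$. By Proposition \ref{restrict}, restriction $H^*(\BM',\Lambda)\to H^*(\BM'_\lambda,\Lambda)$ is bijective for every $m$. A local system of finite abelian groups on $\BM$ becomes constant on a Galois cover. The Hochschild--Serre spectral sequence for this cover finishes the proof.
\end{proof}

\begin{lem}\label{lift}
Let $W$ be $M_S$, or $\BM_S$, or the scheme $M_{\Dol}$. Let $\rho:W'\to W$ be a finite \'etale cover of degree at most $d$, and put $N=d!$. There is a unique action of $\CP^o$ on $W'$ such that
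\[
\rho(x\cdot w)=[N](x)\cdot\rho(w).
\]
Morphisms of covers are equivariant for these actions.
\end{lem}
\begin{proof}
The stack $\CP^o$ acts on $\BM_S$ because it is commutative. Its geometric fibers are connected. Hence a lift along a finite \'etale cover of a morphism defined on $\CP^o\times_AW'$ is determined by its restriction to the unit section. The same holds with two factors $\CP^o$. This gives uniqueness and the last assertion. It also shows that any lift $\CP^o\times_AW'\to W'$ which is the identity on the unit section is an action.

By uniqueness, existence is local on the base. By Proposition \ref{local} and GAGA, we may assume that $W$ is a noetherian scheme obtained from $M_{\Dol}$ by base change, and that $W'$ is algebraic. Consider
\[
\mu:\CP^o\times_AW\to W,\qquad \mu(x,w)=[N](x)\cdot w,
\]
and the projection $\mathrm{pr}$ to $W$. A geometric fiber of $\mathrm{pr}$ is a connected group stack $\CP^o_a$ in characteristic zero. By the K\"unneth formula, $[N]$ induces the $N$-th power map on its fundamental group. The $N$-th power of a permutation of at most $d$ letters is trivial. So $\mu^*W'$ is trivial on every geometric fiber of $\mathrm{pr}$.

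The finite \'etale cover $\mathrm{Isom}(\mathrm{pr}^*W',\mu^*W')$ of $\CP^o\times_AW$ is smooth over $W$, and it has a canonical section over the unit section. The union of the components of its fibers over $W$ which meet this section is open. It maps isomorphically to $\CP^o\times_AW$, since the map is \'etale and is an isomorphism on fibers. This gives an isomorphism $\mathrm{pr}^*W'\simeq\mu^*W'$, which is the required lift.
\end{proof}

\begin{cor}\label{betti}
Assume that $\delta$ is torsion. Let $M_B$ be the component of type $\delta$ of the complex $G$-character variety of a closed surface of genus $g$. Then $M_v$ has the profinite homotopy type of $M_B(\BC)$.
\end{cor}
\begin{proof}
By Theorem \ref{homotopy} and Lemma \ref{facts}.(3),(4), the space $M_v$ has the profinite homotopy type of the scheme $M_{\Dol}$. Descend $X$ to a countable algebraically closed subfield of $K$, and embed this subfield in $\BC$. In characteristic zero, the profinite homotopy type of a scheme of finite type is invariant under extension of algebraically closed fields. Over $\BC$ it is that of the space of complex points \cite[\S12]{AM}. Finally, $M_{\Dol}(\BC)$ is homeomorphic to $M_B(\BC)$ by \cite[\S9]{Si94}.
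\end{proof}

\begin{rmk}
The class $e$ in the proof of Proposition \ref{local} only serves to show that local sections exist. The stack $\CT^o$, the space $\BM$ and the isomorphisms of Theorem \ref{direct} involve no choices. Suppose that $K=\BC_p$, that $X$ is defined over a finite extension $L$ of $\BQ_p$, and that $G$ is split over $L$. Then these isomorphisms commute with the action of $\mathrm{Gal}(\overline L/L)$, by transport of structure. The Tate twist in $\Om$ only rescales Higgs fields, and this acts trivially on cohomology. Hence, for every prime $\ell$, including $\ell=p$, the Galois module $\varprojlim_rH^*(M_v,\BZ/\ell^r)$ is the $\ell$-adic cohomology of a variety over $L$.
\end{rmk}

\end{document}
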